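\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rk}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zsv}{\mathcal Z^{\rm sv}}
\newcommand{\zsv}{\zeta^{\rm sv}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Bax}{\mathsf B}
\newcommand{\Mat}{{\rm Mat}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\ve}{\varepsilon}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\newcommand{\pf}{\noindent{\bf Proof:} }
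\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{\bf Single-valued multiple zeta values in the spectrum of planar
$\mathcal N=4$ super Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove that the conformal dimensions computed by the quantum spectral curve in
the $\mathfrak{sl}(2)$ sector of planar $\mathcal N=4$ super Yang--Mills theory
satisfy
$$\Delta=L+S+\sum_{j\geq1}\gamma_j\,g^{2j},\qquad \gamma_j\in K\cdot\Zsv ,$$
at every loop order. Here $\Zsv$ is Brown's algebra of single-valued multiple zeta
values and $K$ is the number field of the one-loop Baxter polynomial. For the
Konishi operator and all other twist two operators, $K=\Q$. Marboe and Volin had
obtained this statement with the algebra of all multiple zeta values in place of
$\Zsv$, and had observed single-valuedness up to ten loops. The proof combines a
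Birkhoff normal form for difference equations with a cut-off Mellin transform of
single-valued polylogarithms.

\section*{Introduction}
Let us start with a scalar example. The quotient $\Gamma(u+\alpha)/\Gamma(u)$
solves the difference equation $f(u+1)=(1+\alpha/u)f(u)$, and its expansion at
$u=1$, $\alpha=0$ involves all the zeta values $\zeta(k)$. The doubled equation
$\nu(u+1)=(1+\alpha/u)^2\nu(u)$ has the solution
$$\nu(u)=\frac{\Gamma(u+\alpha)\,\Gamma(1-u)}{\Gamma(u)\,\Gamma(1-u-\alpha)},$$
which becomes regular at $u=0$ after only one of the two factors is applied:
\begin{equation}\label{eq:toy}
\Big(1+\frac\alpha u\Big)\nu(u)
=C(\alpha)\exp\Big(-2\sum_{k=3,5,7,\dots}\frac{\zeta(k)}k\big((u+\alpha)^k-u^k\big)\Big).
\end{equation}
The even zeta values have disappeared.

For matrix equations, products of gamma functions are replaced by nested sums, and
zeta values by multiple zeta values. The part of the odd zeta values is then played
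by the algebra $\Zsv$ of {\it single-valued} multiple zeta values \cite{B2}. Its
generators are the odd zeta values, followed from weight $11$ on by special
combinations such as
$$\zsv(3,5,3)=2\zeta(3,5,3)-2\zeta(3)\zeta(3,5)-10\zeta(3)^2\zeta(5).$$

A nonlinear matrix problem of this type is the quantum spectral curve of Gromov,
Kazakov, Leurent and Volin \cite{GKLV1,GKLV2}. It describes the conformal
dimensions of planar $\mathcal N=4$ super Yang--Mills theory as functions of the
coupling $g$. The best studied example is the dimension of the Konishi operator,
$$\Delta=4+12g^2-48g^4+336g^6+\big(-2496+576\zeta(3)-1440\zeta(5)\big)g^8+\cdots .$$
Leurent and Volin \cite{LV} found a new multiple zeta value in this series at eight
loops, and Volin noticed that the result is single-valued (see the introduction of
\cite{B2}). Marboe and Volin \cite{MV1} then gave an algorithm which solves the
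curve order by order for any operator of the $\mathfrak{sl}(2)$ sector. Such an
operator is labelled by a twist $L$, a spin $S$ and a Baxter polynomial $Q$. They
proved that the coefficients of $\Delta$ are combinations of multiple zeta values
over the field of $Q$. They also observed that all the coefficients they computed,
up to ten loops, are single-valued. Whether this persists at all orders has
remained open, even for the Konishi operator, whose series is now known to eleven
loops \cite{MV2}.

We answer this question for the whole $\mathfrak{sl}(2)$ sector. If $K$ is the
field of $Q$, then at every order (see Theorem \ref{thm:main})
\begin{equation}\label{eq:mainintro}
\Delta\in (K\cdot\Zsv)[[g^2]].
\end{equation}
The same holds for the coefficients of the functions ${\bf P}_a$ and $\mu_{ab}$
which make up the curve. In twist two, and so for the Konishi operator, we get
$\Delta\in\Zsv[[g^2]]$ (Corollary \ref{cor:konishi}).

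These are statements about the equations of the curve, with the weak coupling
ansatz of \cite{MV1}. They apply to every solution, to any finite order or to all
orders. We do not study the existence or convergence of solutions, nor the
derivation of the curve from the gauge theory.

The closest earlier result is due to Doroudiani, G\"urdo\u gan and Julius
\cite{DGJ}, who derived single-valuedness for the spectrum of the fishnet model, a
strongly deformed limit of the theory. They use a Mellin transform to turn its
Baxter equation into a Knizhnik--Zamolodchikov system, compare a bilinear pairing
of solutions with Brown's single-valued solution, and conclude order by order. They
name the $\mathcal N=4$ spectrum as an expected further application. Our proof also
uses a Mellin transform and Brown's solution. The fishnet Baxter equation, however,
depends on finitely many charges. Here the difference equation has infinitely many
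unknown coefficients and poles whose order grows with the loop order, and the
unknowns are tied to a second Riemann sheet.

The argument has three parts.

In Section 2 we build a universal noncommutative version of (\ref{eq:toy}). It is
the finite part of a cut-off integral over the complex plane, and shuffle relations
show that its Taylor coefficients lie in $\Zsv$ (Theorem \ref{thm:G}). Integrals of
this kind are familiar from closed string amplitudes \cite{SS,BD}.

In Section 3 we bring any unipotent difference equation into a normal form $N(u)$.
We then show that an antisymmetric solution of $\nu(u+1)=N\nu N^\top$ with moderate
growth, for which $N\nu$ is regular at the origin, is the universal solution times
a constant matrix (Theorem \ref{thm:liouville}). The curve satisfies exactly this
regularity condition.

In Sections 4 and 5 we reduce the highest order coefficients of a solution modulo
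$R=K\cdot\Zsv$. The first two parts show that the result is an infinitesimal
deformation of the {\it one-loop} solution, with values in $\C/R$. The one-loop
solution is rigid (Proposition \ref{prop:rigid}), so the deformation vanishes,
which gives (\ref{eq:mainintro}).

Sections 2 and 3 do not depend on the sector. It is natural to ask whether the
remaining steps extend to the general multiplets of \cite{MV2}, among which some
solutions degenerate at $g=0$. We leave this question open.

\section{Preliminaries}
We write $\nabla f(u)=f(u+1)-f(u)$. A function is called {\it moderate} if it is
meromorphic on $\C$, has poles only in $\Z$, and is bounded by a constant times a
power of $|\im u|$ on the set $0\leq\re u\leq1$, $|\im u|\geq1$. Moderate functions
form an algebra which contains $\C[u,u^{-1}]$. For matrices and formal series, all
analytic notions and estimates are understood coefficient by coefficient.

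\subsection{Single-valued polylogarithms}
Let $\cA=\C\langle\langle e_0,e_1\rangle\rangle$ be the algebra of noncommutative
formal series, graded by word length. We quote the following result of Brown
\cite{B1}; see also \cite{B2} and \cite[Section 2]{S}.

\begin{thm}\label{thm:brown}
There are a single-valued real analytic function $\cL=\sum_w\cL_w\,w$ from
$\C\setminus\{0,1\}$ to $\cA$ with constant term $1$, a series $\cW\in\cA$, and a
series $e_1'\in\cA$ without constant term, with the following properties.
\begin{enumerate}
\item $\displaystyle
\partial_z\cL=\Big(\frac{e_0}z+\frac{e_1}{z-1}\Big)\cL$ and
$\displaystyle\partial_{\bar z}\cL=\cL\,\Big(\frac{e_0}{\bar z}+\frac{e_1'}{\bar z-1}\Big)$.
\item $\cL=|z|^{2e_0}+O(|z|^{1/2})$ at $0$, and
$\cL=|1-z|^{2e_1}\cW+O(|1-z|^{1/2})$ at $1$. At infinity each $\cL_w$ grows at most
like a power of $\log|z|$.
\item $\cL_v\cL_w=\cL_{v\sh w}$, where $\sh$ is the shuffle product, and
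$\cL_{e_1}=\log|1-z|^2$.
\end{enumerate}
\end{thm}

We write $\cW=\sum_w\zsv(w)\,w$. The $\Q$-span $\Zsv$ of the numbers $\zsv(w)$ is a
subalgebra of $\R$, the algebra of single-valued multiple zeta values. By item 2,
$\cL_w(z)$ tends to $\zsv(w)$ as $z\to1$ whenever $w$ begins with $e_0$.

\subsection{The quantum spectral curve at weak coupling}
Fix an integer $L\geq2$ and set
$$\chi=\begin{pmatrix}0&0&0&-1\\0&0&1&0\\0&-1&0&0\\1&0&0&0\end{pmatrix}.$$
Let $h$ be a formal variable and $B_n=\C[h]/(h^n)$. The equations $y+\tilde y=u$
and $y\tilde y=h$ define the series
$$y=u-\frac hu-\cdots,\qquad \tilde y=\frac hu+\cdots$$
in $\Q[u,u^{-1}][[h]]$, and $y$ is invertible in this ring.

\begin{defn}\label{defn:pair}
A normalised pair over a commutative $\Q$-algebra $B$ consists of column vectors
$d\in B[u]^4$ and $c\in B[[u]]^4$ such that
$$d_1=0,\quad d_2=1,\quad \deg d_3\leq L-1,\quad\deg d_4\leq L,\quad d_3(0)=d_4(0)=0,$$
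$$c_1=u+O(u^2),\qquad c_2=1+O(u^2),\qquad c_3=O(u),\qquad c_4=d_4+O(u^2).$$
\end{defn}

Given a normalised pair over $B_n$, write $c=d+\sum_{k\geq1}b_ku^k$ with
$b_k\in B_n^4$, and put
\begin{equation}\label{eq:ansatz}
p=d(u)+\sum_{k\geq1}b_k\tilde y^{\,k}\in B_n[u,u^{-1}]^4,\qquad
\tilde p=d(u)+\sum_{k\geq1}b_k y^k\in B_n((u))^4 .
\end{equation}

\begin{defn}\label{defn:sol}
A solution of order $n\geq 1$ consists of a normalised pair $(d,c)$ over $B_n$ and a
moderate function $\mu$ with values in $\Mat_4(B_n)$, such that $\mu^\top=-\mu$,
$\mu_{14}=\mu_{23}$, and the following conditions hold.
\begin{enumerate}
\item As Laurent series at $u=0$,
\begin{equation}\label{eq:Pmu}
\nabla\mu=p\,\tilde p^\top-\tilde p\,p^\top,\qquad \mu\chi p=y^L\tilde p .
\end{equation}
\item The function $\mu(u)+\mu(u+1)$ is holomorphic at $u=0$.
\end{enumerate}
\end{defn}

Solutions can be truncated to any lower order. We shall see in Section 4 that
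$\mu_{12}(u+\frac12)$ reduces modulo $h$ to a nonzero multiple of a monic
polynomial $Q$. This is the {\it Baxter polynomial}, and its degree $S$ is the
{\it spin}. Let $\kappa$ be the coefficient of $u^{L-1}$ in $d_3$. The
{\it conformal dimension} is the solution $\Delta\in B_n$ of
\begin{equation}\label{eq:Delta}
\big((L+S-2)^2-\Delta^2\big)\big((L-S)^2-\Delta^2\big)=-16L(L-1)\,\kappa,
\qquad\Delta\equiv L+S\bmod h .
\end{equation}

\begin{rk}
This is the setting of \cite[Sections 2, 3.1 and 3.2]{MV1} with the powers of $i$
removed. The spectral parameter there is $v=g(x+1/x)$, a tilde denotes the
continuation $x\mapsto1/x$, and the system reads
$$\tilde\mu-\mu={\bf P}\tilde{\bf P}^\top-\tilde{\bf P}{\bf P}^\top,\qquad
\tilde{\bf P}=\mu\chi{\bf P},\qquad\tilde\mu(v)=\mu(v+i).$$
Put $v=iu$ and $h=-g^2$, so that $gx=iy$ and $g/x=i\tilde y$. Setting
$p=y^{L/2}{\bf P}$ and multiplying $\mu$ by $(g/i)^L$ gives (\ref{eq:Pmu}). After a
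constant diagonal rescaling which preserves $\chi$, the ansatz and gauge choice of
\cite{MV1} become (\ref{eq:ansatz}) and Definition \ref{defn:pair}. Their
asymptotic relation for $A_2A_3=i\kappa$ becomes (\ref{eq:Delta}). Item 2 is their
regularity condition on $\mu+\tilde\mu$. Their algorithm produces combinations of
rational functions, multiple Hurwitz zeta functions and periodic functions bounded
at infinity, all of which are moderate.
\end{rk}

The next lemma exhibits the structure seen in (\ref{eq:toy}).

\begin{lem}\label{lem:U}
For a solution of order $n$, the matrix $U=1+y^{-L}p\,p^\top\chi$ lies in
${\rm SL}_4(B_n[u,u^{-1}])$, and
\begin{equation}\label{eq:U}
U\mu=\mu+p\,\tilde p^\top,\qquad\mu(u+1)=U(u)\,\mu(u)\,U(u)^\top .
\end{equation}
Moreover $U\mu$ is holomorphic at $u=0$.
\end{lem}

\pf We have $\det U=1$ because $p^\top\chi p=0$. Transposing the second equation in
(\ref{eq:Pmu}) gives $p^\top\chi\mu=y^L\tilde p^\top$, whence the first identity.
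It also gives $\tilde p^\top\chi p=y^{-L}p^\top\chi\mu\chi p=0$. Since
$U^\top=1-y^{-L}\chi p\,p^\top$, we obtain
\begin{equation}\label{eq:UmuU}
U\mu U^\top=\mu+p\,\tilde p^\top-\tilde p\,p^\top .
\end{equation}
This proves the second identity for Laurent series at $0$, hence for meromorphic
functions. Finally,
$$2U\mu=\mu(u)+\mu(u+1)+\big(p\,\tilde p^\top+\tilde p\,p^\top\big).$$
The last bracket is a symmetric power series in $y$ and $\tilde y$. It is therefore
a power series in $u$ and $h$.\epf

\section{A cut-off Mellin transform of single-valued polylogarithms}
Consider the subalgebra $\cB=\C\oplus\cA e_0$ of $\cA$ and its elements
$$m_k=(-1)^k(e_0+e_1)^{k-1}e_0,\qquad m_k'=(-1)^k(e_0+e_1')^{k-1}e_0\qquad(k\geq1).$$
A word in the letters $e_0$ and $e_0+e_1$ which ends with $e_0$ is, up to sign and
in a unique way, a product of $m_k$'s. Hence $\cB$ is the completed free algebra on
$m_1,m_2,\dots$, where $m_k$ has degree $k$, and the change of basis from words in
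$e_0,e_1$ is rational. The series $m_k'$ only has terms of degree at least $k$.
We set
$$\cN(u)=1-(u+e_0+e_1)^{-1}e_0=1+\sum_{k\geq1}\frac{m_k}{u^k},$$
$$\cN'(u)=1-(u+e_0+e_1')^{-1}e_0=1+\sum_{k\geq1}\frac{m_k'}{u^k}.$$

\subsection{The finite part and its difference equations}
For $a-b\in\Z$ and $0<\re(a+b)<2$, consider the cut-off integral
$$I_\ve(a,b)=\frac1\pi\int_{|z|>\ve}(1-z)^{a-1}(1-\bar z)^{b-1}\,\cL(z)\,\frac{d^2z}{|z|^2}.$$
Here $d^2z$ is Lebesgue measure, and the weight means $|1-z|^{2b-2}(1-z)^{a-b}$. The
integral converges absolutely at $1$ and at infinity. As $\ve\to0$ it has
logarithmic divergences, and we extract a finite part in the usual way for cut-off
integrals (see e.g.\ \cite{MP}). After multiplication by $e_0$ the counterterm is
explicit.

\begin{prop}\label{prop:J}
\begin{enumerate}
\item The limit
$$\cJ(a,b)=\lim_{\ve\to0}\big(\ve^{2e_0}+I_\ve(a,b)\,e_0\big)\in1+\cA e_0$$
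exists. For fixed $a-b$ the convergence is locally uniform, the limit is
holomorphic in $a$, and it is $O(1+|\im a|)$ on closed substrips.
\item If $0<\re(a+b)<1$ and $a,b\neq0$, then
\begin{equation}\label{eq:rec}
\cJ(a+1,b)=\cN(a)\,\cJ(a,b),\qquad\cJ(a,b+1)=\cJ(a,b)\,\cN'(b).
\end{equation}
\end{enumerate}
\end{prop}

\pf 1. Polar coordinates give
$$\ve^{2e_0}+\frac1\pi\int_{\ve<|z|<1/2}|z|^{2e_0}e_0\,\frac{d^2z}{|z|^2}=4^{-e_0}.$$
On $|z|<\frac12$, the integrand of $I_\ve$ differs from $|z|^{2e_0}/|z|^2$ by
$O\big((1+|a|)|z|^{-3/2}\big)$, which is integrable. On $|z|\geq\frac12$ we use that
the modulus of the weight does not depend on $\im a$. The assertions follow.

2. Stokes' formula has the following consequence. If a small disc around $z_0$ is
removed from the domain, its boundary contributes to
$\frac1\pi\int\partial_z\big(\varphi/(\bar z-\bar z_0)\big)\,d^2z$ minus the mean
value of $\varphi$ on that circle.

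Apply this to $f=(1-z)^a(1-\bar z)^{b-1}\cL/\bar z$. The boundary terms at $1$ and
at infinity vanish because $0<\re(a+b)<1$. We have
$$\partial_zf=\Big(\frac{a+e_1}{z-1}+\frac{e_0}z\Big)f,\qquad
\frac{(1-z)^a}{z-1}=\frac{(1-z)^a-(1-z)^{a-1}}z .$$
Integration over $|z|>\ve$ therefore gives
$$(a+e_0+e_1)\,I_\ve(a+1,b)=(a+e_1)\,I_\ve(a,b)-\ve^{2e_0}+o(1).$$
Multiply on the right by $e_0$ and add $(a+e_0+e_1)\ve^{2e_0}$ to both sides. In the
limit we get $(a+e_0+e_1)\cJ(a+1,b)=(a+e_1)\cJ(a,b)$, which is the first identity.

Put $D=b+e_0+e_1'$. The same computation with $\partial_{\bar z}$ gives
$$I_\ve(a,b+1)\,D=I_\ve(a,b)\,(D-e_0)-\ve^{2e_0}+o(1).$$
Multiply on the right by $D^{-1}e_0$ and add $\ve^{2e_0}$. In the limit we get
$\cJ(a,b+1)=\cJ(a,b)(1-D^{-1}e_0)$.\epf

\subsection{The universal solution}
We set $\cJ(u)=\cJ(u,u)$ for $0<\re u<1$, and
$$\cG(u)=\cJ(u+1,u),\qquad\cG'(u)=\cJ(u,u+1)\qquad\hbox{for }|\re u|<\tfrac12 .$$
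The functions $\cG$ and $\cG'$ are holomorphic at $0$.

\begin{thm}\label{thm:G}
\begin{enumerate}
\item The function $\cJ(u)$ extends to a moderate function with values in $1+\cA e_0$,
and
\begin{equation}\label{eq:JG}
\cG=\cN\cJ,\qquad\cG'=\cJ\cN',\qquad\cJ(u+1)=\cN(u)\,\cJ(u)\,\cN'(u).
\end{equation}
\item The Taylor expansion of $\cG$ at $0$ is
\begin{equation}\label{eq:Taylor}
\cG(u)=1+\sum_{k\geq0}\sum_v\zsv\big(e_0\,(e_1^k\sh v)\big)\;u^k\;v\,e_0 ,
\end{equation}
where $v$ runs over all words. In particular $\cG$, written as a series in $u$ and
the $m_k$, has coefficients in $\Zsv$.
\end{enumerate}
\end{thm}

\pf 1. By (\ref{eq:rec}), the first two identities hold for $0<\re u<\frac12$. They
continue $\cJ$ meromorphically to $-\frac12<\re u<1$, with a pole only at $0$. For
$-\frac12<\re u<0$, equation (\ref{eq:rec}) gives
$\cJ(u+1)=\cN\cG'=\cN\cJ\cN'$. This identity continues $\cJ$ to $\C$ with poles only
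in $\Z$. The growth bound follows from Proposition \ref{prop:J}. Near the two edges
of the strip one uses $\cJ=\cN^{-1}\cG$ and $\cJ(u+1)=\cN\cG'$.

2. We integrate by the residue method of Schnetz \cite{S}. Since
$|1-z|^{2u}=\sum_ku^k\cL_{e_1^k}$, the coefficient of $u^k\,ve_0$ in
$I_\ve(u+1,u)e_0$ is
$$\frac1\pi\int_{|z|>\ve}\frac{\cL_{e_1^k}\,\cL_v}{z\bar z(1-\bar z)}\,d^2z
=\frac1\pi\int_{|z|>\ve}\partial_z\Big(\frac{\Phi}{\bar z(1-\bar z)}\Big)d^2z,
\qquad\Phi=\cL_{e_0(e_1^k\sh v)} .$$
Here we have used the shuffle relations and the differential equation. Infinity
contributes nothing to Stokes' formula. The point $1$ contributes
$\Phi(1)=\zsv(e_0(e_1^k\sh v))$. The circle $|z|=\ve$ contributes minus the mean of
$\Phi/(1-\bar z)$. This mean tends to zero unless $k=0$ and $v$ is a power of $e_0$.
In that case it equals, up to $o(1)$, the coefficient of $ve_0$ in $\ve^{2e_0}$, so it
is cancelled by the counterterm.\epf

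\section{Unipotent difference equations}
By a nilpotent algebra we mean an associative algebra $\fn$ without unit such that
$\fn^j=0$ for some $j$.

\subsection{A Birkhoff normal form}
The following factorisation is a variant of the Birkhoff decomposition used in
renormalisation \cite{CK}, twisted by the shift. It is obtained from the same kind
of recursion.

\begin{lem}\label{lem:birkhoff}
Let $\fn$ be a nilpotent $\Q$-algebra and $V\in1+\fn[u,u^{-1}]$. There is a unique
pair $T\in1+u\,\fn[u]$, $N\in1+u^{-1}\fn[u^{-1}]$ such that
$$V(u)\,T(u)=T(u+1)\,N(u).$$
\end{lem}

\pf Write $V=1+v$, $T=1+t$ and $N=1+q$. The equation becomes
$$\nabla t+q=v+v\,t-t(u+1)\,q .$$
The map $(t,q)\mapsto\nabla t+q$ is a bijection from
$u\,\fn[u]\times u^{-1}\fn[u^{-1}]$ to $\fn[u,u^{-1}]$, and the same holds with $\fn^j$
in place of $\fn$. The right hand side modulo $\fn^{j+1}$ depends only on $(t,q)$
modulo $\fn^j$. Iteration therefore reaches a unique solution in finitely many
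steps.\epf

\subsection{Two Liouville theorems}
Let $B$ be a finite dimensional commutative $\C$-algebra, and let
$\fn\subset\Mat_r(B)$ be a nilpotent $\C$-subalgebra. Let
$$N(u)=1+\sum_{k\geq1}N_ku^{-k}\in1+u^{-1}\fn[u^{-1}].$$
The substitution $m_k\mapsto N_k$ kills all monomials of large degree. It thus
defines a homomorphism $\cB\to\C\oplus\fn$ which sends $\cN$ to $N$. We denote the
images of $\cN',\cJ,\cG,\cG'$ by $N',J,G,G'$. Then $N'\in1+u^{-1}\fn[u^{-1}]$. All
these functions take values in $1+\fn$, so their inverses are finite geometric
series.

\begin{thm}\label{thm:liouville}
Let $\nu$ be a moderate function with values in $\Mat_r(B)$. Assume that
$$\nu^\top=-\nu,\qquad\nu(u+1)=N(u)\,\nu(u)\,N(u)^\top,$$
and that $N\nu$ is holomorphic at $0$. Then there is a constant matrix
$\Lambda\in\Mat_r(B)$ such that
$$N(u)\,\nu(u)=G(u)\,\Lambda .$$
\end{thm}

\pf The function $\Lambda(u)=J(u)^{-1}\nu(u)$ is moderate, and we have to show that
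it is constant. From (\ref{eq:JG}) we get
$$\Lambda(u)=G^{-1}\,(N\nu),\qquad
\Lambda(u+1)=G'^{\,-1}\,(\nu N^\top)=-\,G'^{\,-1}\,(N\nu)^\top .$$
Both right hand sides are holomorphic at $u=0$. Hence $\Lambda$ is holomorphic on
the closed strip $0\leq\re u\leq1$. It also satisfies
\begin{equation}\label{eq:Lambda}
N'(u)\,\Lambda(u+1)=\Lambda(u)\,N(u)^\top .
\end{equation}

Filter $\Mat_r(B)$ by the subspaces
$F^j=\sum_{k+l=j}\fn^k\,\Mat_r(B)\,(\fn^\top)^l$, where $\fn^0=\C$. They vanish for
large $j$. We prove by induction that $\Lambda$ is constant modulo $F^j$, the case
$j=0$ being trivial. Suppose that $\Lambda=\Lambda_0+\Lambda_1(u)$, with $\Lambda_0$
constant and $\Lambda_1$ taking values in $F^j$. Then (\ref{eq:Lambda}) gives
$$\nabla\Lambda_1\equiv\Lambda_0N^\top-N'\Lambda_0\pmod{F^{j+1}} .$$
The left hand side is holomorphic at $0$. The right hand side is a polynomial in
$u^{-1}$ without constant term. So both vanish modulo $F^{j+1}$. The class of
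$\Lambda_1$ modulo $F^{j+1}$ is then an entire periodic function of polynomial
growth, hence a constant.\epf

The second statement is purely algebraic. It will replace Liouville's theorem over
rings in which no analysis is available.

\begin{lem}\label{lem:alg}
Let $B$ be any commutative ring, and let $N=1+\sum_{k\geq1}N_ku^{-k}$ be a finite sum
with $N_k\in\Mat_r(B)$. Assume that the $B$-algebra without unit $\fm$ generated by the
$N_k$ is nilpotent. Let $G\in1+\fm[[u]]$ and $\Lambda\in\Mat_r(B)$. If
$N^{-1}G\Lambda$ is a power series in $u$, then $N\Lambda=G\Lambda=\Lambda$.
\end{lem}

\pf For $k\geq1$, the coefficient of $u^{-k}$ in $N^{-1}G$ lies in $-N_k+\fm^2$. The
assumption thus gives $N_k\Lambda\in\fm^2\Lambda$ for all $k$. Hence
$\fm\Lambda\subset\fm^2\Lambda$, and iterating this inclusion yields
$\fm\Lambda=0$.\epf

\section{The one-loop system}
\begin{defn}
A one-loop solution over a commutative $\Q$-algebra $B$ consists of a normalised
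pair $(d,c)$ over $B$ and an antisymmetric polynomial matrix $\mu\in\Mat_4(B[u])$
such that
\begin{equation}\label{eq:oneloop}
\mu_{14}=\mu_{23},\qquad\nabla\mu=d\,c^\top-c\,d^\top,\qquad\mu\chi d=u^Lc .
\end{equation}
\end{defn}
The last equation forces $c$ to be a polynomial.

\subsection{The Baxter equation}
The results of this subsection are known. For polynomiality and the Baxter equation
see \cite[Section 3.2]{MV1}, and for the standard arguments on Bethe roots see
\cite{KBI}. We include proofs in our conventions.

\begin{lem}\label{lem:poly}
A solution of order $1$ is a one-loop solution over $\C$.
\end{lem}

\pf For $h=0$ we have $y=u$, $p=d$ and $\tilde p=c$. So we only have to show that
$\mu$ is a polynomial. By Lemma \ref{lem:U}, $\mu=U\mu-d\,c^\top$ is holomorphic at
$0$. By (\ref{eq:Pmu}) it is also holomorphic at $1$. As $U^{\pm1}$ have no pole
except at $0$, equation (\ref{eq:U}) shows that $\mu$ is entire.

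Put $D={\rm diag}(u^{-1},1,u^{L-1},u^L)$. At infinity $D^{-1}d=O(1)$ and
$d^\top\chi D=O(u^{L-1})$. Hence $D(u+1)^{-1}U(u)D(u)$ and its inverse are
$1+O(1/u)$. When we move $k$ unit steps away from the strip $0\leq\re u\leq1$,
outside a bounded set, the norm of $D^{-1}\mu D^{-1}$ is therefore multiplied by at
most $\prod_{j\leq k}(1+C/j)=O(k^C)$. Thus $\mu$ has polynomial growth on $\C$, and
it is a polynomial.\epf

For a one-loop solution over any $B$, put $A=\mu_{12}$. In components,
(\ref{eq:oneloop}) gives
\begin{align}
&c_1=-\nabla A,\qquad\mu_{13}=d_3A-u^Lc_1,\qquad\nabla\mu_{13}=-d_3c_1,\label{eq:c1}\\
&\mu_{14}=\mu_{23}=d_4A-u^Lc_2,\qquad\nabla\mu_{14}=-d_4c_1,\label{eq:c2}\\
&u^Lc_3=d_4\mu_{13}-d_3\mu_{23},\label{eq:c3}\\
&c_4=\nabla\mu_{24}+d_4c_2,\quad\mu_{34}=d_3\mu_{24}-d_4\mu_{14}+u^Lc_4,\quad
\nabla\mu_{34}=d_3c_4-d_4c_3 .\label{eq:c4}
\end{align}
Define the Baxter operator by
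\begin{align*}
\Bax f&=\nabla(u^L\nabla f)+f(u+1)\,\nabla d_3\\
&=(u+1)^Lf(u+2)+u^Lf(u)-\tau(u)f(u+1),
\end{align*}
where $\tau=(u+1)^L+u^L-\nabla d_3$. Eliminating $\mu_{13}$ from (\ref{eq:c1}) and
$\mu_{14}$ from (\ref{eq:c2}), we find
\begin{equation}\label{eq:baxter}
\Bax A=0,\qquad\nabla A=-u+O(u^2),
\end{equation}
\begin{equation}\label{eq:second}
\nabla(u^Lc_2)=A(u+1)\,\nabla d_4 .
\end{equation}
We also note that
\begin{equation}\label{eq:degree}
\Bax u^k=\big(k(k+L-1)+(L-1)\kappa\big)\,u^{k+L-2}+\hbox{lower terms}.
\end{equation}

Let now $B=\C$ and $S=\deg A$. By (\ref{eq:baxter}) and (\ref{eq:degree}) we have
$S\geq2$ and
\begin{equation}\label{eq:kappa}
(L-1)\kappa=-S(S+L-1).
\end{equation}
The leading coefficient in (\ref{eq:degree}) then vanishes only for $k=S$. So the
kernel of $\Bax$ on polynomials is $\C A$.

\begin{lem}\label{lem:roots}
For a one-loop solution over $\C$, the roots $w_1,\dots,w_S$ of $A(u+1)$ are simple
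and have the form $w_j=-\frac12+ir_j$ with $r_j\in\R$.
\end{lem}

\pf The Baxter equation at $u=w_j$ gives the Bethe equations
\begin{equation}\label{eq:bethe}
(w_j+1)^L\prod_k(w_j-w_k+1)+w_j^L\prod_k(w_j-w_k-1)=0 .
\end{equation}
Suppose that $w_j$ has maximal real part and $\re w_j>-\frac12$. Then
$|w_j+1|>|w_j|$. Moreover, for all $k$, the number $|w_j-w_k+1|$ is nonzero and at
least $|w_j-w_k-1|$. This contradicts (\ref{eq:bethe}). Roots to the left of the
line $\re u=-\frac12$ are excluded in the same way.

On this line the function $E=(u+1)^LA(u+2)/(u^LA(u))$ has neither zeros nor poles.
At $u=-\frac12+ir$ we have
$$\frac{E'}E=\frac L{r^2+\frac14}+\sum_k\frac2{1+(r-r_k)^2}>0 .$$
So the zeros of $1+E=\tau A(u+1)/(u^LA(u))$ on the line are simple.\epf

\subsection{Rigidity}
For a module $M$ over a commutative ring $K$, we write $K\oplus\eta M$ for the
algebra in which $\eta^2=0$.

\begin{prop}\label{prop:rigid}
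Let $(d,c,\mu)$ be a one-loop solution over $\C$, and let $K$ be the field generated
by the coefficients of its Baxter polynomial $Q$.
\begin{enumerate}
\item $K$ is a number field, and all coefficients of $d$, $c$ and $\mu$ lie in $K$.
\item Let $M$ be a $K$-vector space. A one-loop solution over $K\oplus\eta M$ which
reduces to $(d,c,\mu)$ at $\eta=0$ has zero component in $\eta M$.
\end{enumerate}
\end{prop}

\pf {\it Step 1: the polynomials $A$ and $d_3$.} Both terms in (\ref{eq:bethe}) are
nonzero. Taking the logarithmic derivative of their ratio along a variation
$(t_j)$ of the roots, we obtain the linearised Bethe equations
\begin{equation}\label{eq:gaudin}
\frac{L\,t_j}{r_j^2+\frac14}+\sum_k\frac{2\,(t_j-t_k)}{1+(r_j-r_k)^2}=0 .
\end{equation}
The matrix of this system, the Gaudin matrix, is strictly diagonally dominant and
hence invertible. Thus $(w_j)$ is an isolated solution of polynomial equations over
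$\Q$, and $K$ is a number field. By (\ref{eq:baxter}) and $d_3(0)=0$, the
polynomials $A$ and $d_3$ have coefficients in $K$.

Consider a deformation as in item 2, with components $A+\eta\dot A$ and
$d_3+\eta\dot d_3$. We claim that $\dot A=\dot d_3=0$. Applying linear forms
$M\to K$, we may assume that $M=K$. Then
$$\Bax\dot A+A(u+1)\nabla\dot d_3=0 .$$
The second term has degree at most $S+L-2$, so $\deg\dot A\leq S$ by
(\ref{eq:degree}). Since the roots are simple, $(A+\eta\dot A)(u+1)$ factors over
$\C\oplus\eta\C$ as a constant unit times $\prod_j(u-w_j-\eta t_j)$. The deformed
roots satisfy (\ref{eq:bethe}). So the $t_j$ satisfy (\ref{eq:gaudin}) and vanish.
Hence $\dot A$ is a multiple of $A$, and the normalisation in (\ref{eq:baxter})
gives $\dot A=0$. Then $\nabla\dot d_3=0$, so $\dot d_3=0$.

\smallskip
Both items will now follow from one assertion: a one-loop solution over a nonzero
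commutative $K$-algebra, with the given $A$ and $d_3$, has all its coefficients in
$K$. We determine the remaining unknowns from successive linear systems over $K$.
It suffices to check that the homogeneous systems have no nonzero solution over
$\C$.

\smallskip
{\it Step 2: the polynomials $c_2$ and $d_4$.} They satisfy (\ref{eq:second}) and the
conditions of Definition \ref{defn:pair}. The homogeneous system is
$$\nabla(u^Lf)=A(u+1)\nabla q,\qquad f=O(u^2),\qquad q(0)=0,\qquad\deg q\leq L .$$
It implies $\deg f\leq S$ and $(w_j+1)^Lf(w_j+1)=w_j^Lf(w_j)$. The rational function
$f(u)/\big(A(u)A(u+1)\big)$ vanishes at infinity and has at most simple poles. Its
residues at $w_j$ and $w_j+1$ are
$$\frac{f(w_j)}{A(w_j)\,A'(w_j+1)}\qquad\hbox{and}\qquad
\frac{f(w_j+1)}{A(w_j+2)\,A'(w_j+1)} .$$
They are opposite by (\ref{eq:bethe}). The function therefore equals $\nabla(s/A)$
for a polynomial $s$ of degree less than $S$, that is,
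$$f=s(u+1)A(u)-s(u)A(u+1).$$
If $s\neq0$, the right hand side has degree exactly $S+\deg s-1$, because
$\deg s\neq S$. Hence $s=\alpha+\beta u$ and $f=\beta A+s\,c_1$. Since $A(0)\neq0$ and
$c_1=u+O(u^2)$, the condition $f=O(u^2)$ gives $\beta=0$ and then $\alpha=0$. So
$f=0$ and $q=0$.

\smallskip
{\it Step 3: the other components.} Equations (\ref{eq:c1})--(\ref{eq:c3}) now give
$c_1$, $\mu_{13}$, $\mu_{14}$, $\mu_{23}$ and $c_3$ over $K$. Eliminating $c_4$ and
$\mu_{34}$ from (\ref{eq:c4}) expresses $\Bax\mu_{24}$ as a known polynomial over
$K$. The normalisations of $c_2$ and $c_4$ give $\nabla\mu_{24}=O(u^2)$. A solution
of the homogeneous system is a multiple of $A$, and it vanishes because
$\nabla A=-u+O(u^2)$. Thus $\mu_{24}$ is defined over $K$, and by (\ref{eq:c4}) so
are $c_4$ and $\mu_{34}$.\epf

\begin{rk}
For the Konishi operator, $L=S=2$ and $Q=u^2+\frac1{12}$. One finds
$$A=-\tfrac12\big(u^2-u+\tfrac13\big),\quad d_3=-6u,\quad d_4=12u^2,\quad
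c_1=u,\quad c_2=1-3u^2 .$$
\end{rk}

\subsection{Triangular form}
\begin{lem}\label{lem:T0}
Let $(d,c,\mu)$ and $K$ be as in Proposition \ref{prop:rigid}, and let
$U_0=1+u^{-L}d\,d^\top\chi$. There is a matrix $T_0\in{\rm GL}_4(K[u])$ such that
$T_0(u+1)^{-1}U_0(u)T_0(u)$ is upper triangular with unit diagonal.
\end{lem}

\pf We have $\mu_{13}\equiv u^LA(u+1)$ modulo $A$. By Lemma \ref{lem:roots}, $A$ and
$\mu_{13}$ are therefore coprime. Choose $f,s\in K[u]$ with $As-\mu_{13}f=1$. Let
$T_0$ have the columns
$$\xi_1=(0,0,0,1)^\top,\quad\xi_2=(0,A,\mu_{13},0)^\top,\quad
\xi_3=(0,f,s,0)^\top,\quad\xi_4=(1,0,0,0)^\top .$$
Its determinant is $\pm1$. Since $d^\top\chi=(d_4,-d_3,1,0)$, equation (\ref{eq:c1})
gives
$$U_0\xi_1=\xi_1,\qquad U_0\xi_2=\xi_2(u+1)+(d_4\nabla A)\,\xi_1 .$$
Moreover $U_0$ preserves the first coordinate, because $d_1=0$. The transformed
matrix is thus upper triangular, and its first, second and fourth diagonal entries
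are $1$. Its determinant is $1$, so the third diagonal entry is $1$ as well.\epf

\section{Single-valuedness of the spectrum}
Let $(d,c,\mu)$ be a solution of order $n$. By Lemma \ref{lem:poly}, its reduction
modulo $h$ is a one-loop solution. Let $K$ be the field of its Baxter polynomial.
Let $R=K\cdot\Zsv$ be the $K$-span of $\Zsv$, a subalgebra of $\C$. From now on, the
{\it coefficients of the solution} are the elements of $B_n$ which occur as
coefficients of $d$, of $c$, or of the Laurent expansion of $\mu$ at $0$.

\subsection{Specialisation of solutions}
A ring homomorphism applied to Laurent coefficients need not respect the shift
$u\mapsto u+1$, since the shift involves analytic continuation. The next
proposition overcomes this difficulty for homomorphisms which are linear over $R$.

\begin{prop}\label{prop:spec}
Let $\cC\subset B_n$ be an $R$-subalgebra which contains $h$ and the coefficients of
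the solution. Let $\rho:\cC\to B$ be a homomorphism of commutative $R$-algebras with
$\rho(h)=0$. Then the Laurent series $\rho(\mu)$ is a polynomial, and
$(\rho(d),\rho(c),\rho(\mu))$ is a one-loop solution over $B$.
\end{prop}

\pf Let $\fn\subset\Mat_4(B_n)$ consist of the matrices which are strictly upper
triangular modulo $h$. This is an algebra with $\fn^{4n}=0$. By Lemma \ref{lem:T0},
$$V(u)=T_0(u+1)^{-1}U(u)\,T_0(u)\in1+\fn[u,u^{-1}],$$
and the coefficients of $V$ have entries in $\cC$. We apply Lemma \ref{lem:birkhoff}
to $V$ and the algebra $\fn\cap\Mat_4(\cC)$, and multiply the resulting polynomial
factor by $T_0$ on the left. This gives $T\in{\rm GL}_4(\cC[u])$ and
$N=1+\sum_kN_ku^{-k}$, with $N_k\in\fn\cap\Mat_4(\cC)$, such that
\begin{equation}\label{eq:gauge}
U(u)\,T(u)=T(u+1)\,N(u).
\end{equation}

The function $\nu=T^{-1}\mu\,(T^{-1})^\top$ is moderate and antisymmetric. By Lemma
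\ref{lem:U} it satisfies $\nu(u+1)=N\nu N^\top$, and
$$N\nu=T(u+1)^{-1}\,(U\mu)\,(T^{-1})^\top$$
is holomorphic at $0$. Theorem \ref{thm:liouville} provides a constant matrix
$\Lambda$ with
\begin{equation}\label{eq:param}
\mu=T\,N^{-1}G\,\Lambda\,T^\top .
\end{equation}
By Theorem \ref{thm:G}, each Taylor coefficient of $G-1$ is a finite
$\Zsv$-linear combination of nonempty products of the $N_k$. Hence $G$ and $G^{-1}$
have entries in $\cC[[u]]$. Solving (\ref{eq:param}) for $\Lambda$ shows that
$\Lambda\in\Mat_4(\cC)$.

We can therefore apply $\rho$ to all these objects, and we denote the images by a
bar. Since $\rho(h)=0$, the images of $y$, $p$, $\tilde p$ are $u$, $\bar d$,
$\bar c$. The $\bar N_k$ generate a nilpotent $B$-algebra $\fm$. Since $\rho$ is
linear over $\Zsv$, we have $\bar G\in1+\fm[[u]]$.

By Lemma \ref{lem:U}, $\bar\mu=\rho(U\mu)-\bar d\,\bar c^\top$ is a power series. By
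(\ref{eq:param}), so is $\bar N^{-1}\bar G\bar\Lambda$. Lemma \ref{lem:alg} gives
$\bar N\bar\Lambda=\bar G\bar\Lambda=\bar\Lambda$. Consequently
$$\bar\mu=\bar T\,\bar\Lambda\,\bar T^\top$$
is a polynomial. The matrix $\bar\Lambda$ is antisymmetric because $\bar\mu$ is, so
we also have $\bar\Lambda\bar N^\top=\bar\Lambda$. As $T$ is a polynomial, $\rho$ can be
applied to (\ref{eq:gauge}), and we find
$$\bar U\bar\mu\,\bar U^\top=\bar T(u+1)\,\bar N\bar\Lambda\bar N^\top\,\bar T(u+1)^\top
=\bar\mu(u+1).$$
The image of (\ref{eq:UmuU}) now reads
$\nabla\bar\mu=\bar d\,\bar c^\top-\bar c\,\bar d^\top$. The other equations in
(\ref{eq:oneloop}) and the normalisations involve no shift, so they are preserved
by $\rho$.\epf

\subsection{The conformal dimension at all loop orders}
\begin{thm}\label{thm:main}
Let $L\geq2$ and $n\geq1$. Let $(d,c,\mu)$ be a solution of order $n$, let $K$ be the
number field generated by the coefficients of its Baxter polynomial, and let
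$R=K\cdot\Zsv$. Then all coefficients of the solution lie in $R[h]/(h^n)$, and so
does its conformal dimension $\Delta$.

In particular, a solution to all orders has
$\Delta\in(K\cdot\Zsv)[[g^2]]$.
\end{thm}

\pf We use induction on $n$. For $n=1$ the coefficients lie in $K$, by Lemma
\ref{lem:poly} and Proposition \ref{prop:rigid}.

Let $n\geq2$. By the induction hypothesis applied to the truncated solution, all
coefficients lie in the $R$-subalgebra
$$\cC=R+Rh+\cdots+Rh^{n-2}+\C\,h^{n-1}\subset B_n .$$
Consider the $R$-module $M=\C/R$ and the map
$$\rho:\cC\to R\oplus\eta M,\qquad
\rho\Big(\sum_{j<n}a_jh^j\Big)=a_0+\eta\,[a_{n-1}] .$$
In a product $(\sum a_jh^j)(\sum a_j'h^j)$ of elements of $\cC$, the coefficient of
$h^{n-1}$ is congruent to $a_0a_{n-1}'+a_{n-1}a_0'$ modulo $R$. So $\rho$ is a
homomorphism of $R$-algebras. It kills $h$, also when $n=2$, because $[1]=0$.

By Proposition \ref{prop:spec}, the image of the solution under $\rho$ is a one-loop
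solution over $R\oplus\eta M$. Its value at $\eta=0$ is the reduction of $(d,c,\mu)$
modulo $h$, which is defined over $K$. It is therefore a one-loop solution over
$K\oplus\eta M$. By Proposition \ref{prop:rigid}, its component in $\eta M$
vanishes. This says that the terms of order $h^{n-1}$ also lie in $R$, which
completes the induction.

It remains to treat $\Delta$. Let $P(\Delta)\in\Q[\Delta]$ be the left hand side of
(\ref{eq:Delta}), and let $\kappa_0$ be the reduction of $\kappa$ modulo $h$. By
(\ref{eq:kappa}),
$$P(L+S)=16LS(L+S-1)=-16L(L-1)\kappa_0,$$
while
$$P'(L+S)=8(L+S)(LS+L+S-1)\neq0 .$$
By the formal inverse function theorem, (\ref{eq:Delta}) has a unique solution, and
it is a power series with rational coefficients in
$\kappa-\kappa_0\in hR[h]/(h^n)$. Hence $\Delta\in R[h]/(h^n)$. The last assertion
follows by truncation, since $h=-g^2$.\epf

\begin{cor}\label{cor:konishi}
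For operators of twist $L=2$ and any spin, and in particular for the Konishi
operator, every coefficient of the weak coupling expansion of $\Delta$ lies in
$\Zsv$.
\end{cor}

\pf For $L=2$, equation (\ref{eq:kappa}) gives $d_3=-S(S+1)u$ modulo $h$. The
operator $\Bax$ is then defined over $\Q$, and so is its one-dimensional kernel.
Hence $K=\Q$.\epf

\begin{rk}
The Baxter polynomial of \cite{MV1} is $i^SQ(-iv)$. It has real coefficients by Lemma
\ref{lem:roots}. They generate a field $K_0$ with $K\subset K_0(i)$, and $K=K_0$ when
$Q$ is even. Since $\Zsv\subset\R$, every real element of $K\cdot\Zsv$ lies in
$K_0\cdot\Zsv$. For real $\Delta$, the assertion of Theorem \ref{thm:main} about
$\Delta$ therefore also holds with $K_0$ in place of $K$.
\end{rk}

\end{document}
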